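\documentclass{amsart}
\usepackage{amssymb,amscd}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lot}{\otimes^{L}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mth}[thm]{Main theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
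\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{conv}{Note on notation}

\begin{document}

\title[$K$-regularity of operator algebras]{$K$-regularity of von Neumann algebras and of tracial $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rosenberg conjectured that the group $K_0$ of a $C^*$-algebra does not change when polynomial variables are adjoined. We prove this for every von Neumann algebra $A$, and in all degrees of algebraic $K$-theory:
\[
K_n(A)\cong K_n(A[t_1,\dots,t_r])\qquad(n\in\Z,\ r\ge1).
\]
We obtain the same result for simple unital $C^*$-algebras with strict comparison and a unique trace. These include the UHF algebras, the irrational rotation algebras and the reduced $C^*$-algebras of nonabelian free groups.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Adjoining polynomial variables to a ring $A$ may enlarge its algebraic $K$-groups. The maps
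\[
K_n(A)\to K_n(A[t_1,\dots,t_r])
\]
are split injective, and for $r=1$ the cokernel is Bass' group $NK_n(A)$. One calls $A$ \emph{$K_n$-regular} if these maps are bijective for all $r$, and \emph{$K$-regular} if this holds for all $n\in\Z$. The classical examples are the regular noetherian rings. Although infinite dimensional $C^*$-algebras are never noetherian, Rosenberg conjectured that every $C^*$-algebra is $K_0$-regular (see \cite{ros} and \cite[\S4]{mah}). We prove the conjecture, and its analogue in every degree, for two classes of algebras.

Write $\cK$ for the compact operators, $1_r\in A\otimes\cK$ for the unit of $M_r(A)$, and $\precsim$ for Cuntz subequivalence. If $\tau$ is a tracial state on $A$ and $a\in(A\otimes\cK)_+$, put $d_\tau(a)=\lim_k(\tau\otimes\mathrm{Tr})(a^{1/k})$.

\begin{mth}\label{mt}
A unital $C^*$-algebra $A$ is $K$-regular in each of the following cases.
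\begin{itemize}
\item[(a)] $A$ is a von Neumann algebra.
\item[(b)] $A$ has a faithful tracial state $\tau$ such that every $a\in(A\otimes\cK)_+$ with $d_\tau(a)<\infty$ satisfies $a\precsim1_r$ for some $r$.
\end{itemize}
\end{mth}

For such $A$, every finitely generated projective $A[t_1,\dots,t_r]$-module is therefore stably extended from $A$, and the $K$-theory of $A$ coincides with its homotopy $K$-theory. Condition (b) is a weak comparison property. Recall that $A$ has \emph{strict comparison by traces} if $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$.

\begin{cor}\label{simple}
Let $A$ be a simple unital $C^*$-algebra with strict comparison by traces. If its set of extremal tracial states is finite and nonempty, then $A$ is $K$-regular.
\end{cor}
\begin{proof}
The average $\tau$ of the extremal traces $\tau_1,\dots,\tau_k$ is faithful. If $r>k\,d_\tau(a)$, then $d_{\tau_i}(a)<r$ for all $i$, so $a\precsim1_r$.
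\end{proof}

By \cite{ror2} the corollary covers all simple unital exact algebras which absorb the Jiang--Su algebra and have a unique trace. Examples are the UHF algebras, the irrational rotation algebras and the Jiang--Su algebra itself. By \cite{agkp} it also covers $C^*_r(F_n)$ for $n\ge2$. Our next corollary is proved in Section \ref{sproof}.

\begin{cor}\label{seq}
Let $M_1,M_2,\dots$ be von Neumann algebras, $M=\prod M_k$ their bounded product and $J=\bigoplus M_k$ their $c_0$-sum. Then $J$ and $M/J$ are $K$-regular.
\end{cor}

Let us compare these statements with what was known. Stable $C^*$-algebras are $K$-regular \cite[Thm. 3.4]{ros}; this rests on Higson's homotopy invariance theorem \cite{hig} and on the excision theorem of Suslin and Wodzicki \cite{sw}. Mahanta treated $\mathcal O_\infty$-stable algebras \cite[Thm. 4.1]{mah}, and the work of Corti\~nas and Phillips \cite{cp} reduces properly infinite algebras to stable ones. Commutative $C^*$-algebras are $K$-regular too. This was stated by Rosenberg and proved by Corti\~nas and Thom \cite[Thm. 1.5]{ct}, and Aoki \cite{aoki} gave another proof. The first group of results needs infinitely many orthogonal copies of the algebra inside itself, and the second uses algebraic geometry. Neither tool is available for a $\mathrm{II}_1$ factor or a UHF algebra, and we know of no earlier proof of $K_0$-regularity for any algebra of these two kinds. We do not settle the conjecture for arbitrary $C^*$-algebras; see Remark \ref{open}.

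\smallskip
\noindent{\it Outline of the proof of \ref{mt}.} By a theorem of Davis it is enough to show that $NK_*(A)=0$. In case (a) we may assume that $A$ is finite. There are four steps.

\smallskip
\noindent a) {\it A vanishing range} (Section \ref{scoc}). Over a ring of finite weak dimension, adding cells of very negative degree to a dg algebra changes its $K$-theory only in very negative degrees. Efimov \cite{ef} proved sharper estimates of this kind for categories with bounded $t$-structures, and asked for versions without coherence. We use his tower of deformed tensor algebras, together with a square of Land and Tamme \cite{lt}.

\smallskip
\noindent b) {\it Linearization} (Section \ref{slin}). From (a) we obtain a homology theory $\Phi_*(R;N)$ of bimodules $N$ over a $\Q$-algebra $R$ of finite weak dimension. It vanishes above a degree which depends only on the weak dimension, it kills commutators, and $\Phi_*(R;R)=0$ implies $NK_*(R)=0$. Its construction is dual to that of stable $K$-theory \cite{dm}; such a duality is proposed in the introduction of \cite{ef}. To prove that a class in $\Phi_n$ is zero, we shall lift it to a complex whose homology lies in very low degrees.

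\smallskip
\noindent c) {\it From bounded operators to $L^p$} (Section \ref{slp}). Let $M$ be the finite von Neumann algebra generated by $A$. We prove that $\Phi_*(A;A)\cong\Phi_*(A;L^p(M))$ for $0<p\le1$. For this we show that the cohomology of a product of $m$ free groups with coefficients in a noncommutative $L^p$-space vanishes below degree $m$. The space is not locally convex, and the contracting homotopies are chosen at random.

\smallskip
\noindent d) {\it Differentiation at a generic point} (Section \ref{sgen}). We prove that the map $\Phi_*(A;A)\to\Phi_*(A;\bigcup_pL^p(M))$ is zero. The analytic input is that the kernel of a polynomial matrix over $M$ has a square integrable derivative at almost every point. The idea that transcendental scalars carry the vanishing of $NK$ from high degrees to low ones comes from work of Corti\~nas, Haesemeyer, Walker and Weibel on commutative rings \cite{chww}. \qed

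\smallskip
Section \ref{sproof} assembles these steps. The facts about operators of finite rank which are needed in (c) are proved in the Appendix.

\begin{conv}
Complexes are graded homologically. We write $\tp N\le t$ if $H_iN=0$ for $i>t$. The symbol $\K$ denotes the rationalized nonconnective $K$-theory spectrum. For a map $C\to B$ we write $\K(B,C)$ for the cofiber of $\K(C)\to\K(B)$, and $\K_i(B,C)$ for its homotopy groups. In Sections \ref{scoc} and \ref{slin}, tensor products, tensor algebras, pullbacks and quotients are derived.
\end{conv}

\section{Coconnective extensions}\label{scoc}

\noindent{\sc Summary.} We factor a map of dg algebras $C\to B$ through a tower whose layers are governed by split extensions lying one degree lower (Lemma \ref{tower}). This reduces the vanishing of $\K_i(B,C)$ to a statement about $K_0$, which we check directly (Theorem \ref{range}). \qed

\bigskip
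Fix a $\Q$-algebra $R$ of weak dimension at most $d$. For a complex $N$ of left $R$-modules, write $\fd N\le t$ if $\tp(E\otimes_RN)\le t$ for every right $R$-module $E$. We have
\[
\tp N\le\fd N\le\tp N+d,\qquad \tp(X\otimes_RN)\le\tp X+\fd N.
\]
A dg $\Q$-algebra $C$ with a map $R\to C$ is \emph{admissible} if $\fd(C/R)\le-1$. For $j\ge1$, a \emph{$j$-extension} is a map $C\to B$ of dg algebras under $R$ such that $C$ is admissible and $\fd(B/C)\le-j$. Then $B$ is admissible too.

Let $\cP[b,t]$ be the closure of $\{0\}\cup\{C[i]:b\le i\le t\}$ under extensions and retracts. Every perfect right $C$-module lies in some $\cP[b,t]$. If $C$ is admissible, the objects of $\cP[b,t]$ have $\tp\le t$.

\begin{lem}\label{cells}
Let $C$ be admissible and let $X$ be a right $C$-module with $\tp X\le t$.
\begin{itemize}
\item[(a)] For every left $C$-module $N$, $\tp(X\otimes_CN)\le t+\fd N$.
\item[(b)] Every map from an object of $\cP[b,t']$ to $X$ factors through an object of $\cP[b,t+d]$.
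\end{itemize}
\end{lem}
\begin{proof}
Let $b\in\Z\cup\{-\infty\}$ and $U_0=X$. Given $U_k$, let $X_k=\tau_{\ge b}U_k$, truncated as a complex of $R$-modules, and let $U_{k+1}$ be the cone of $X_k\otimes_RC\to U_k$. The triangle
\[
X_k\otimes_R(C/R)\to\tau_{<b}U_k\to U_{k+1}
\]
shows inductively that $\tp U_k\le t$. The map $U_k\to U_{k+1}$ is zero on homology in degrees $\ge b$, so $U=\colim U_k$ has no homology in those degrees. The fiber $F$ of $X\to U$ has an exhaustive filtration with quotients $X_k\otimes_RC$. Taking $b=-\infty$ gives $F=X$, and (a) follows.

A map as in (b) lifts to $F$, because $\tp U<b$. Call a module \emph{good} if every map to it from a perfect module factors through $\cP[b,t+d]$. Good modules are closed under filtered colimits. They are also closed under extensions. Indeed, let $Y'\to Y\to Y''$ be a triangle with good ends, and let $P\to Y$ be a map with $P$ perfect. Factor $P\to Y''$ through $P''\in\cP[b,t+d]$, and let $P_0$ be the fiber of $P\to P''$. Factor the induced map $P_0\to Y'$ through $P'\in\cP[b,t+d]$. Then $P\to Y$ factors through $P\sqcup_{P_0}P'$, which is an extension of $P''$ by $P'$.

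Now $X_k$ is equivalent to a complex of flat $R$-modules in degrees $[b,t+d]$. By Lazard's theorem $X_k\otimes_RC$ is good. Hence $F$ is good.
\end{proof}

Given a map $\eta:C\to B$, put $C'=C\times_BC$ and consider the diagonal $C\to C'$. Let $C_1$ be the algebra obtained from the tensor algebra $T_C(B)$ by identifying the bimodule map $\eta$ with the unit. There is a canonical factorization $C\to C_1\to B$. Iterating it gives algebras $C=C_0\to C_1\to C_2\to\cdots$ over $B$. This is the tower used in \cite{ef}, and part (a) below is a case of the main construction of \cite{lt}.

\begin{lem}\label{tower}
\begin{itemize}
\item[(a)] There is a natural equivalence $\K(C_1,C)\simeq\Sigma\K(C',C)$.
\item[(b)] $\colim C_k\simeq B$.
\item[(c)] The bimodule $B/C_1$ has an exhaustive filtration with quotients $(B/C)^{\otimes_Ck}[1]$, $k\ge2$.
\item[(d)] If $C\to B$ is a $j$-extension, then $C\to C'$ is a $(j+1)$-extension and $C_1\to B$ is a $(2j-1)$-extension. In particular every $C_k\to B$ is a $j$-extension.
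\end{itemize}
\end{lem}
\begin{proof}
Consider the stable category of triples $(X,Y,\varphi)$, with $X,Y\in\Perf(C)$ and $\varphi:X\to Y\otimes_CB$. Its $K$-theory is $\K(C)\oplus\K(C)$. It is generated by $(C,0,0)[-1]$ and $(0,C,0)$, and the complex of maps from the first to the second is $B$. The cone of the map $1\in B$ is $(C,C,\eta)$. Its endomorphism algebra is $C'$, so it generates a copy of $\Perf(C')$. Dividing by this subcategory inverts the map $1$, and yields $\Perf(C_1)$ by the universal property of $C_1$. By localization, the cofiber of $\K(C)\to\K(C_1)$ agrees with that of a projection $\K(C')\to\K(C)$. The diagonal splits the projection, and (a) follows.

Word length filters $C_1$ with quotients $(B/C)^{\otimes_Ck}$, $k\ge0$. The words of length at most one give a bimodule section $B\to C_1$ of $C_1\to B$. Thus $B/C_1\simeq(C_1/B)[1]$, which proves (c). These sections interleave the tower with the constant tower $B$, which proves (b). Finally $C'/C\simeq(B/C)[-1]$, and $\fd(B/C)^{\otimes_Ck}\le-kj$ by \ref{cells}(a). This gives (d).
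\end{proof}

If $B=C\oplus N$ is a trivial square zero extension, part (a) reads
\begin{equation}\label{tensor}
\K(T_C(N),C)\simeq\Sigma\K(C\oplus N[-1],C).
\end{equation}

\begin{thm}\label{range}
If $C\to B$ is a $j$-extension, then $\K_i(B,C)=0$ for $i+j\ge d+2$.
\end{thm}
\begin{proof}
We first show that $K_0(C)\to K_0(C')$ is onto when $j\ge d+1$. As in the preceding proof, view $\Perf(C')$ as the thick subcategory of triples generated by $(C,C,\eta)$. The image of $\Perf(C)$ consists of the triples $(X,X,\eta)$. For $(X,Y,\varphi)\in\Perf(C')$, the map $X\otimes_CB\to Y\otimes_CB$ induced by $\varphi$ is an equivalence, since this is so for the generator. By \ref{cells}(a), tensoring with $B$ preserves the highest nonzero homology group. Hence $\tp X=\tp Y$, and $X=0$ implies $Y=0$.

Suppose $X\in\cP[b,t]$. Then $\tp(Y\otimes_C(B/C))\le t-j$. By \ref{cells}(b), the map $X\to Y\otimes_C(B/C)$ factors through some $X''\in\cP[b,t-1]$. Let $X'$ be the fiber of $X\to X''$. The restriction of $\varphi$ to $X'$ lifts to $Y$, so there is a triangle
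\[
(X',X',\eta)\to(X,Y,\varphi)\to(X'',Y'',\varphi'')
\]
in $\Perf(C')$. Surjectivity follows by induction on $t-b$.

By the fundamental theorem, $K_{-k}(C')$ is a natural retract of $K_0(C'[\Z^k])$; for dg algebras see \cite{kk}. The ring $R[\Z^k]$ has weak dimension at most $d+k$. Applying the above over this ring, we obtain
\begin{equation}\label{neg}
\K_{-k}(C',C)=0\qquad(k\ge0,\ j\ge d+k+1).
\end{equation}

By \ref{tower}, $\K_i(B,C)$ vanishes if all the groups $\K_{i-1}(C_k\times_BC_k,C_k)$ do. For $i\le1$ and $i+j\ge d+2$ they vanish by \eqref{neg}. For $i\ge2$ they vanish by induction on $i$, because $C_k\to C_k\times_BC_k$ is a $(j+1)$-extension.
\end{proof}

\section{The linear part of Nil}\label{slin}

\noindent{\sc Summary.} We decompose the $K$-theory of a graded algebra into weights, and show that the weight one part of $\K(T_R(N))$ is exact in $N$ when $\fd N\le0$. This defines the functor $\Phi$ (Theorem \ref{phi}). We then prove a trace property (\ref{trace}) and a lifting property for products of free groups (\ref{lift}). \qed

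\bigskip
A \emph{graded algebra} is a dg $\Q$-algebra with an additional grading by nonnegative \emph{weights}. For $\lambda\in\Q$, let $\sigma_\lambda$ be the endomorphism which multiplies weight $w$ by $\lambda^w$. For rings, the next lemma is part of the theory of Witt vector operations on $NK_*$; see \cite{wei} and \cite{chww}.

\begin{lem}\label{weights}
\begin{itemize}
\item[(a)] If $B$ is a graded algebra, then $\K_i(B)$ is the direct sum over $w\ge0$ of subspaces on which each $\sigma_\lambda$ acts by $\lambda^w$. The summand of weight zero is $\K_i(B_0)$.
\item[(b)] If $R$ is a $\Q$-algebra and the weight one part of $\K_i(R[t])$ is zero, then $NK_i(R)=0$.
\end{itemize}
\end{lem}
\begin{proof}
We begin with $B[t]$, graded by $t$, for an arbitrary dg algebra $B$. Let $\Nil$ be the category of finite dimensional $\Q$-vector spaces with a nilpotent endomorphism $y$. We have $\Perf(B\oplus B[-1])=\Perf(B)\otimes D^b(\Nil)$. Under \eqref{tensor}, the substitution $t\mapsto\lambda t$ corresponds to the functor $[\lambda]:(V,y)\mapsto(V,\lambda y)$.

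Put $E_k=\Q[y]/y^k$. A class $\xi\in\K_*(B\oplus B[-1])$ comes from $\Perf(B)\otimes D^b(\mathrm{mod}\,E_k)$ for some $k$; fix a preimage. A nilpotent matrix $\alpha\in M_r(E_k)$ defines an exact functor $V\mapsto(V^r,\alpha)$ from $\mathrm{mod}\,E_k$ to $\Nil$, and hence a class $\alpha\cdot\xi$. By additivity, this depends additively on the class of $\alpha$ in the Grothendieck group of nilpotent endomorphisms over $E_k$. That group is $\Z\oplus NK_1(E_k)$, and it is detected by $r$ and $\det(1-t\alpha)$ \cite[Ch. XII]{bass}. Thus
\[
\alpha\cdot\xi=r\xi_0+\ell(\log\det(1-t\alpha))
\]
for a class $\xi_0$ and a $\Q$-linear map $\ell$. Setting $\xi_w=\ell(-t^wy^w/w)$ for $w\ge1$, we get $[\lambda]\xi=\sum_{w<k}\lambda^w\xi_w$.

If $B$ is graded, $\sigma_\lambda$ is the composite of $B\to B[t]$, $b\mapsto bt^{\mathrm{wt}(b)}$, with $t\mapsto\lambda t$ and evaluation at $1$. So $\sigma_\lambda\xi$ is polynomial in $\lambda$ for every $\xi\in\K_i(B)$. As $\sigma_\lambda\sigma_\mu=\sigma_{\lambda\mu}$, part (a) follows.

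For (b), let $F_w(V,y)=(V,y^w)$, and let $V_w(V,y)$ be $V^w$ with the endomorphism $(v_1,\dots,v_w)\mapsto(yv_w,v_1,\dots,v_{w-1})$. Let $\xi$ have weight $w\ge1$. Since $F_w[\lambda]=[\lambda^w]F_w$, the class $F_w\xi$ has weight one, and so is zero. The functor $V_wF_w$ is given by a matrix $\alpha$ with $\det(1-t\alpha)=1-t^wy^w$. Hence
\[
0=V_wF_w\xi=w(\xi_0+\xi_w+\xi_{2w}+\cdots)=w\xi.
\]
This proves $NK_i(R)\otimes\Q=0$, and $NK_i(R)$ is a $\Q$-vector space by \cite{wei}.
\end{proof}

For a graded algebra $B$, regard $\K(B)$ as a $\Q[x]$-module spectrum with $x$ acting by $\sigma_2$, and let $\K^1(B)$ be its localization at the prime $(x-2)$. Its homotopy groups are the weight one parts. We use the same notation for relative spectra.

\begin{lem}\label{two}
Let $C\to B$ be a $1$-extension of graded algebras, with $R$ in weight zero. If $B/C$ is concentrated in weights $\ge2$, then $\K^1(B,C)=0$.
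\end{lem}
\begin{proof}
Suppose not. Among all $j$-extensions with cofiber in weights $\ge2$, and all $i$ with $\K^1_i(B,C)\ne0$, choose one with $i+j$ maximal. This is possible by \ref{range}. By \ref{tower} we may replace it by some $C_k\to C_k\times_BC_k$, and $(i,j)$ by $(i-1,j+1)$. We may therefore assume that $j\ge2$ and that $B=C\oplus N$ as a $C$-bimodule.

Now $C_1=T_C(N)$. It has two nonnegative gradings, by the tensor degree $k$ and by the weight minus $2k$. By \ref{weights}(a), only $k\ge1$ contributes to $\K(C_1,C)$. So this spectrum has weights $\ge2$, and $\K_i^1(B,C_1)=\K^1_i(B,C)\neq0$. But $C_1\to B$ is a $(2j-1)$-extension with cofiber in weights $\ge2$, and $2j-1>j$. This contradicts maximality.
\end{proof}

\begin{defn}
A \emph{pair} $(R,N)$ consists of a $\Q$-algebra $R$ of finite weak dimension and a complex $N$ of $R$-bimodules with $\tp N<\infty$. Give $N$ weight one, and put
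\[
\Psi(R;N)=\K^1(T_R(N)),\qquad \Phi(R;N)=\holim_r\Sigma^r\Psi(R;N[-r]).
\]
The transition maps are the canonical maps $\Sigma\Psi(R;N[-1])\to\Psi(R;N)$ of a functor which preserves zero. We write $\Phi_n$ for $\pi_n\Phi$.
\end{defn}

Both constructions are functorial in the pair. A nonunital homomorphism $R\to S$ also induces a map. For this, extend it to a unital map $R\times\Q\to S$ and use $T_{R\times\Q}(N)=T_R(N)\times\Q$.

\begin{thm}\label{phi}
Let $R$ have weak dimension at most $d$.
\begin{itemize}
\item[(a)] $\Phi(R;-)$ preserves cofiber sequences of complexes, and filtered colimits of bimodules.
\item[(b)] If $\fd N\le0$, then $\Phi(R;N)=\Psi(R;N)$. In particular $\Phi(R;R)=\K^1(R[t])$.
\item[(c)] $\Phi_n(R;N)=0$ for $n\ge\tp N+2d+2$.
\end{itemize}
\end{thm}
\begin{proof}
By \eqref{tensor}, $\Psi(R;N)\simeq\Sigma\K^1(R\oplus N[-1])$. Let $N'\to N\to N''$ be a cofiber sequence whose terms have $\fd\le0$. Put $C=R\oplus N'[-1]$ and $B=R\oplus N[-1]$. By \ref{tower}, Lemma \ref{two} applies to $C_1\to B$. We get a natural equivalence
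\[
\K^1(B,C)\simeq\Sigma\K^1(C',C),\qquad C'=R\oplus N'[-1]\oplus N''[-2].
\]
Grade the last two summands separately. Then \ref{weights}(a) shows that the projection induces $\K^1(C',C)\simeq\K^1(R\oplus N''[-2])$. By naturality for the map to the sequence $0\to N''\to N''$, it follows that $\K^1(B,C)\to\K^1(R\oplus N''[-1])$ is an equivalence.

So $\Psi(R;-)$ is exact on complexes with $\fd\le0$. In particular, the tower defining $\Phi(R;N)$ is constant as soon as $\fd N[-r]\le0$. This proves (a) and (b), since $K$-theory preserves filtered colimits. If $\fd N\le0$, then \ref{range} gives $\Psi_n(R;N)=0$ for $n\ge d+2$. Part (c) follows by applying this to $N[-\tp N-d]$.
\end{proof}

The next statement is a derived form of a known symmetry of Nil groups \cite{dkr,vog}.

\begin{prop}\label{trace}
Let $R$ and $S$ be $\Q$-algebras of finite weak dimension. Let $X$ and $Y$ be complexes of $(R,S)$- and $(S,R)$-bimodules with $\tp X,\tp Y<\infty$. There is an equivalence, natural in $(R,S,X,Y)$,
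\[
\Phi(R;X\otimes_SY)\simeq\Phi(S;Y\otimes_RX).
\]
\end{prop}
\begin{proof}
Let $T=T_{R\times S}(X\oplus Y)$, with $X$ in weight one and $Y$ in weight zero. Let $e,f\in T$ be the units of $R$ and $S$. Then $eTe=T_R(X\otimes_SY)$. There is a triangle of right $T$-modules
\[
Y\otimes_ReT\to fT\to S,
\]
and $\Hom_T(eT,S)=0$. Hence the quotient of $\Perf(T)$ by $\Perf(eTe)$ is $\Perf(S)$, and $\K(T)\simeq\K(eTe)\oplus\K(S)$. Thus $\K^1(eTe)\simeq\K^1(T)$. In the same way $\K^1(fTf)\simeq\K^1(T)$, where $fTf=T_S(Y\otimes_RX)$. Now replace $X$ by $X[-r]$ and pass to the limit.
\end{proof}

\begin{lem}\label{comm}
Let $(f,\theta):(R,N)\to(S,P)$ be a map of pairs with $f$ unital, and let $u\in S$ be a unit commuting with $f(R)$. Then $(f,u\theta-\theta u)$ induces zero on $\Phi_*$. So does any finite sum of such maps with the same $f$.
\end{lem}
\begin{proof}
By \ref{phi}(a), the induced map is additive in $\theta$. The maps $(f,u\theta)$ and $(f,\theta u)$ differ by conjugation by $u$. This is an inner automorphism of each $T_S(P[-r])$, so it acts trivially on $K$-groups.
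\end{proof}

\begin{notation}\label{cube}
Let $G=F_1\times\dots\times F_m$, where $F_k$ is free on $g_{k,1},\dots,g_{k,l}$. Let $P$ be a vector space with endomorphisms $\delta_{k,a}$ ($k\le m$, $a\le l$) which commute for distinct values of $k$. The maps $\delta_k=(\delta_{k,a})_a:P\to P^l$ define an $m$-cube, and we write $\cC(P)$ for its total complex. It has a summand $P^{l^{|S|}}$ in degree $-|S|$ for each $S\subset\{1,\dots,m\}$, and there is a projection $\cC(P)\to P$.

For an $R$-bimodule $N$, this applies to the $R[G]$-bimodule $N_G=\Q[G]\otimes N\otimes\Q[G]$, with the bimodule endomorphisms
\[
\delta_{k,a}(g\otimes n\otimes g')=gg_{k,a}\otimes n\otimes g'-g\otimes n\otimes g_{k,a}g'.
\]
\end{notation}

\begin{prop}\label{lift}
Let $\theta:N\to N_G$ be the map $n\mapsto1\otimes n\otimes1$. For every $y\in\Phi_n(R;N)$, the class $\theta_*y\in\Phi_n(R[G];N_G)$ lifts to $\Phi_n(R[G];\cC(N_G))$.
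\end{prop}
\begin{proof}
The ring $R[G]$ has weak dimension at most $d+m$. Suppose first that $m=1$, and allow $N$ to be a complex. Then $\delta_{1,a}\theta=g_{1,a}\theta-\theta g_{1,a}$, so $(\delta_1\theta)_*=0$ by \ref{comm}. By exactness, $\theta_*y$ lifts to the fiber of $\delta_1$, which is $\cC(N_G)$. For general $m$, apply this to one factor after another.
\end{proof}

\section{From bounded operators to $L^p$}\label{slp}

\noindent{\sc Summary.} We prove that $\Phi(A;-)$ vanishes on $L^2(M)/A$ and on $L^p(M)/L^2(M)$ (Theorem \ref{lp}). Both bimodules can be amplified by an infinite dimensional Hilbert space without changing $\Phi$ (Lemma \ref{corner}). After amplification, the first is handled by a commutator identity, and the second by \ref{lift} and the vanishing result \ref{random}. \qed

\bigskip
The following is well known; compare \cite{wod}.

\begin{lem}\label{wdim}
A unital $C^*$-algebra $A$ has weak dimension at most $2$. It is the directed union of countable $\Q$-subalgebras of weak dimension at most $2$.
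\end{lem}
\begin{proof}
Let $f,x,v$ be matrices over $A$ with $fx=0$ and $xv=0$. Put $x'=(xx^*)^{1/4}$ and $x''=\lim_{\epsilon\downarrow0}(xx^*+\epsilon)^{-1/4}x$. Then $x=x'x''$, $fx'=0$ and $x''v=0$. By the equational criterion $\ker f$ is flat, which gives the first assertion. The same argument applies to any subalgebra closed under $x\mapsto(x',x'')$, and every countable set lies in a countable subalgebra of this kind.
\end{proof}

\begin{notation}\label{setting}
In this section, the next one and the Appendix, we are in one of two cases.
\begin{itemize}
\item[(a)] $A=M$ is a finite von Neumann algebra, $Z$ is its center, and $\tau:M\to Z$ is the center valued trace.
\item[(b)] $(A,\tau)$ is as in \ref{mt}(b), $M$ is the weak closure of $A$ in the GNS representation of $\tau$, and $Z=\C$.
\end{itemize}
In both cases $Z\subset A$. Let $\cH$ be a separable infinite dimensional Hilbert space and $e\in B(\cH)$ a projection of rank one. Put $\cN=M\mathbin{\bar\otimes}B(\cH)$, and write $\tau$ also for $\tau\otimes\mathrm{Tr}$. Let $\cB=\cN$ in case (a), and let $\cB\subset\cN$ be the multiplier algebra of $A\otimes\cK(\cH)$ in case (b). The $C^*$-algebra $\cB$ contains $A\otimes1$ and $1\otimes B(\cH)$, and $e\cB e=A$. Let $I=\cB e\cB$ be the algebraic ideal generated by $e$, and $\bar I$ its norm closure.

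For $p>0$, let $L^p$ be the space of closed densely defined operators $w$ affiliated with $\cN$ for which $\tau(|w|^p)$ is bounded. Put $\|w\|_p^p=\|\tau(|w|^p)\|$ and $L^p(M)=eL^pe$. Then $\|w\|_p$ is the supremum, over the normal states $\varphi$ of $Z$, of the usual quasi-norms for the traces $\varphi\tau$. So the standard facts \cite{fk} carry over. The space $L^p$ is a complete $\cN$-bimodule, H\"older's inequality holds, and $\tau|v+w|^p\le\tau|v|^p+\tau|w|^p$ for $p\le1$.
\end{notation}

We shall twice make a choice which depends on a state of $Z$. The next lemma glues such choices. It is trivial when $Z=\C$.

\begin{lem}\label{patch}
Let $(X_\omega)$ be a family in the extended positive part of $Z$, and let $c>0$. Suppose that for each normal state $\varphi$ of $Z$ there is an $\omega$ with $\varphi(X_\omega)\le c$. Then there are orthogonal projections $\pi_\alpha\in Z$ with sum $1$, and indices $\omega_\alpha$, such that $\pi_\alpha X_{\omega_\alpha}\le2c$.
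\end{lem}
\begin{proof}
Take a maximal orthogonal family of nonzero projections with this property. If $\pi=1-\sum\pi_\alpha\ne0$, choose $\varphi$ with $\varphi(\pi)=1$ and $\omega$ with $\varphi(X_\omega)\le c$. The projection $\pi\chi_{[0,2c]}(X_\omega)$ is nonzero, which contradicts maximality.
\end{proof}

Fix $0<p\le1$. We consider the $\cB$-bimodules $P=E/E_0$, where
\begin{equation}\label{EE}
(E,E_0)=(L^2,\ L^2\cap\bar I)\qquad\text{or}\qquad(E,E_0)=(L^p,\ L^p\cap L^2).
\end{equation}
Their corners $ePe$ are $L^2(M)/A$ and $L^p(M)/L^2(M)$ respectively.

\begin{lem}\label{corner}
The map of pairs $\iota:(A,ePe)\to(\cB,P)$, given by $a\mapsto a\otimes1$ and the inclusion, induces an equivalence on $\Phi$.
\end{lem}
\begin{proof}
By Proposition \ref{firm}, $\cB e\lot_AeP\simeq P$. Apply \ref{trace} to the map of quadruples $(A,A,A,ePe)\to(\cB,A,\cB e,eP)$. It identifies $\iota_*$ with the map induced by the isomorphism of $A$-bimodules $ePe\to eP\lot_\cB\cB e$.
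\end{proof}

Choose $l$ with $2l^{-p/2}\le1/8$. Let $G$ be as in \ref{cube}, let $\cH=\ell^2(G)$, and let $e$ be the projection onto the basis vector $1\in G$. Write $\lambda$ for the left regular representation, and $u_{k,a}$ for the unitary given by right multiplication by $g_{k,a}$. On any $\cB$-bimodule put
\[
\delta_{k,a}(w)=u_{k,a}w-wu_{k,a}.
\]

\begin{prop}\label{random}
For $E=L^p$ and for $E=L^p\cap L^2$, the complex $\cC(E)$ has homology only in degree $-m$.
\end{prop}
\begin{proof}
Put $\nu(w)=\tau|w|^p$ in the first case, and $\nu(w)=\tau|w|^p+\tau|w|^2$ in the second. Fix $k$ and omit it from the notation. Let $p_a$ and $q_a$ be the projections of $\ell^2(G)$ onto the elements whose $k$-th coordinate is a reduced word ending in $g_a$ and in $g_a^{-1}$, respectively. These $2l$ projections are mutually orthogonal, and $u_a^*p_au_a=1-q_a$. Define $\Theta_a:E\to E$ and $h_a:E^l\to E$ by
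\[
\Theta_a(w)=q_aw+u_a^*p_awu_a,\qquad h_a(c)=u_a^*p_ac_a.
\]
Then $h_a\delta=1-\Theta_a$. These maps commute with the $\delta_{k',a'}$ for $k'\neq k$.

The function $x\mapsto x^{p/2}$ is operator concave and operator monotone, so
\[
\frac1l\sum_a\tau|p_aw|^p\le\tau\Big(\Big(\frac1l\sum_aw^*p_aw\Big)^{p/2}\Big)\le l^{-p/2}\,\tau|w|^p.
\]
The same holds for the $q_a$. Also $\tau|\Theta_aw|^2=\tau|q_aw|^2+\tau|p_aw|^2$, as the two terms of $\Theta_aw$ have orthogonal ranges. By the choice of $l$,
\begin{equation}\label{mean}
\frac1l\sum_a\nu(\Theta_aw)\le\frac18\,\nu(w).
\end{equation}

For a sequence $\omega=(a_1,a_2,\dots)$ in $\{1,\dots,l\}$, put
\[
\rho_n=\sum_{i=1}^n\Theta_{a_1}\cdots\Theta_{a_{i-1}}h_{a_i},\qquad\text{so that}\qquad\rho_n\delta=1-\Theta_{a_1}\cdots\Theta_{a_n}.
\]
Suppose that finitely many elements $c\in E^l$ and $w\in E$ are given, and set
\[
X_\omega=\sum_{i\ge1}4^i\Big(\sum_c\nu(\Theta_{a_1}\cdots\Theta_{a_{i-1}}h_{a_i}c)+\sum_w\nu(\Theta_{a_1}\cdots\Theta_{a_i}w)\Big).
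\]
Choose the $a_i$ independently and uniformly. Applying \eqref{mean} to $a_1$, then to $a_2$, and so on, we find that the expectation of $\varphi(X_\omega)$ is bounded independently of the normal state $\varphi$. Apply \ref{patch}, and use the sequence $\omega_\alpha$ on the summand cut out by $\pi_\alpha$. The $i$-th terms above then have $\nu=O(4^{-i})$. Since $E$ is complete, we obtain linear maps $\rho_n:E^l\to E$, commuting with the $\delta_{k',a'}$ for $k'\ne k$, such that
\begin{equation}\label{conv}
\rho_nc\text{ converges for each given }c,\qquad\rho_n\delta w\to w\text{ for each given }w.
\end{equation}

Now let $c$ be a cycle of $\cC(E)$ whose component $c_S$ is zero unless $S\supset\{1,\dots,k-1\}$. Write $\cC(E)$ as the fiber of $\delta_k:\cC'\to(\cC')^l$, where $(\cC',\partial')$ is the complex formed with the other $m-1$ factors. Then $c=(c_0,c_1)$ with $\delta_kc_0=\partial'c_1$. Choose the $\rho_n$ for the components of $c_1$ and $c_0$, and let $b=\lim\rho_nc_1$. By \eqref{conv},
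\[
\partial'b=\lim\rho_n\partial'c_1=\lim\rho_n\delta_kc_0=c_0.
\]
The $\rho_n$ act componentwise, so $b_S=0$ unless $S\supset\{1,\dots,k-1\}$. Hence $c-\partial(b,0)$ is supported on the sets containing $\{1,\dots,k\}$. Doing this for $k=1,\dots,m$ shows that every cycle of degree $>-m$ is a boundary.
\end{proof}

\begin{thm}\label{lp}
For $0<p\le1$, the map $\Phi(A;A)\to\Phi(A;L^p(M))$ is an equivalence.
\end{thm}
\begin{proof}
By \ref{phi}(a) and \ref{corner}, it suffices to show that $\iota_*=0$ in both cases of \eqref{EE}.

Consider the first case. Choose isometries $v_1,v_2\in B(\cH)$ with orthogonal ranges, and put $\psi(x)=v_1xv_1^*+v_2xv_2^*$. The projection $\psi^j(e)$ has rank $2^j$, so $b=\sum_{j\ge0}2^{-j}\psi^j(e)$ converges in the Hilbert--Schmidt norm. We have the following identity, of a kind familiar from \cite{pt}:
\[
e=b-\tfrac12\psi(b)=\tfrac12\sum_{i=1}^2[v_i^*+2,\ v_ib].
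\]
The formula $n\mapsto n\otimes v_ib$ defines an $A$-bimodule map $L^2(M)/A\to P$, and $v_i^*+2$ is a unit of $\cB$ commuting with $A\otimes1$. So $\iota_*=0$ by \ref{comm}.

Consider the second case. Let $N=ePe$ and $y\in\Phi_n(A;N)$. Choose $m\ge\max(1,7-n)$ and take $\cH=\ell^2(G)$. Let $A'\subset\cB$ be the $C^*$-algebra generated by $A\otimes1$ and $\lambda(G)$. It commutes with the $u_{k,a}$, so $\cC(P)$ is a complex of $A'$-bimodules. By \ref{random}, $\tp\cC(P)\le1-m$. Hence $\Phi_n(A';\cC(P))=0$, by \ref{wdim} and \ref{phi}(c).

Map $N_G$ to $P$ by $g\otimes n\otimes g'\mapsto\lambda(g)n\lambda(g')$. This commutes with the $\delta_{k,a}$, because $\lambda(g_{k,a})e=u_{k,a}e$ and $e\lambda(g_{k,a})=eu_{k,a}$. We obtain maps of pairs
\[
(A[G],\cC(N_G))\to(A',\cC(P))\to(\cB,P).
\]
By \ref{lift}, $\iota_*y$ is in the image of their composite. So $\iota_*y=0$.
\end{proof}

\section{Generic points}\label{sgen}

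\noindent{\sc Summary.} Put $\cL=\bigcup_{p>0}L^p(M)$; it is a ring by H\"older's inequality. We show that at a suitable point, every $\cL$-valued solution of a polynomial linear system can be continued to first order (Lemma \ref{generic}). Thus a certain complex of jets remains exact after applying $\Hom(Y,-)$ for finitely presented $Y$. We deduce that $\Phi_*(A;A)\to\Phi_*(A;\cL)$ is zero (Theorem \ref{dies}). \qed

\bigskip
\begin{lem}\label{generic}
Let $\mathcal F$ be a countable set of matrices over $M[z_1,\dots,z_m]$. There is an $m$-tuple $s$ of units of $Z$ with the following property. For every $f\in\mathcal F$, every $i$, and every column $v$ over $\cL$ with $f(s)v=0$, there is a column $v'$ over $\cL$ with
\[
f(s)v'+\partial_if(s)v=0.
\]
\end{lem}
\begin{proof}
Let $q(s)$ be the projection onto the kernel of $f(s)$, and put $x(s)=\partial_if(s)q(s)$. Extend $\tau$ to square matrices by summing diagonal entries, and define
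\[
X_{f,i}(s)=\sup_{\epsilon>0}\tau\big(x^*(ff^*+\epsilon)^{-1}x\big).
\]
The expression on the right increases as $\epsilon$ decreases.

Let $\varphi$ be a normal state of $Z$. For $s\in\C^m$ put $h=f^*f+\epsilon$ and $u_\epsilon(s)=\varphi\tau(\log h)$. Since $f$ is holomorphic and $1-fh^{-1}f^*=\epsilon(ff^*+\epsilon)^{-1}$, we have
\[
\kappa_\epsilon:=\partial_i\bar\partial_iu_\epsilon=\varphi\tau\big(\epsilon h^{-1}(\partial_if)^*(ff^*+\epsilon)^{-1}\partial_if\big)\ge\varphi\tau\big(x^*(ff^*+\epsilon)^{-1}x\big).
\]
The inequality holds because $\epsilon h^{-1}\ge q$. Thus $\varphi(X_{f,i})\le\liminf_k\kappa_{1/k}$.

Suppose that $f$ has $r$ columns and degree at most $D$, with $D\ge1$. As a function of $s_i$ alone, $u_\epsilon$ is subharmonic and bounded above by $2rD\log^+|s_i|$ plus a constant. By Jensen's formula, the integral of $\kappa_\epsilon$ over the $s_i$-plane is at most $\pi rD$. Let $\Omega\subset\C^m$ be the product of the annuli $1\le|s_j|\le2$. By Fubini's theorem and Fatou's lemma, the mean of $\liminf_k\kappa_{1/k}$ over $\Omega$ is at most $rD$.

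Choose constants $c_{f,i}>0$ with $\sum c_{f,i}\,r(f)D(f)<1$. For every $\varphi$ there is then an $s\in\Omega$ with $\varphi(\sum c_{f,i}X_{f,i}(s))\le1$. By \ref{patch}, we obtain $s=\sum\pi_\alpha s_\alpha$, with $s_\alpha\in\Omega$, for which every $X_{f,i}(s)$ is bounded.

At this $s$, let $q'$ be the projection onto $\ker f^*$. Since $(ff^*+\epsilon)^{-1}\ge q'/\epsilon$, we have $q'x=0$. Let $f^\dagger$ be the Moore--Penrose inverse of $f$ over the algebra of operators affiliated with $M$, and put $b=f^\dagger x$. Then $fb=x$ and $\tau(b^*b)=X_{f,i}(s)$. So $b$ has entries in $L^2(M)$. If $fv=0$, then $v=qv$, and $v'=-bv$ is the required column.
\end{proof}

We shall also need Auslander's category of coherent functors \cite{aus}, in the form of a ring. Let $R$ be a $\Q$-algebra. Let $Y$ and $Y'$ run through a set of representatives of the finitely presented left $R$-modules, which includes $R$. Put
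\[
X=\bigoplus_YY,\qquad\Lambda_0=\bigoplus_{Y,Y'}\Hom_R(Y,Y'),\qquad\Lambda=\Q\oplus\Lambda_0.
\]
Maps are composed from left to right, so that $X$ is an $(R,\Lambda)$-bimodule and $R=\Hom_R(R,R)$ is a corner of $\Lambda$. For a left $R$-module $U$, the sum $U^\sharp=\bigoplus_Y\Hom_R(Y,U)$ is a left $\Lambda$-module containing $U$. There is an evaluation map $X\otimes_\Lambda U^\sharp\to U$.

\begin{lem}\label{aus}
The ring $\Lambda$ has weak dimension at most $2$.
\end{lem}
\begin{proof}
The ideal $\Lambda_0$ has local units, so $\Lambda/\Lambda_0=\Q$ is flat. It therefore suffices to consider right modules $U$ with $U\Lambda_0=U$. These are the covariant additive functors on finitely presented left $R$-modules, and they are filtered colimits of finitely presented functors. For a map $g:Y\to Y'$, the sequence of projective functors
\[
0\to\Hom(\operatorname{coker}g,-)\to\Hom(Y',-)\to\Hom(Y,-)
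\]
is exact. So finitely presented functors have projective dimension at most $2$.
\end{proof}

\begin{thm}\label{dies}
The map $\Phi_n(A;A)\to\Phi_n(A;\cL)$ is zero for all $n\in\Z$.
\end{thm}
\begin{proof}
Let $y\in\Phi_n(A;A)$. By \ref{wdim} and \ref{phi}(b), $y$ comes from a class $y_0\in\Phi_n(A_0;A_0)$, where $A_0\subset A$ is a countable $\Q$-subalgebra of weak dimension at most $2$. Fix $m\ge\max(1,8-n)$, and put
\[
R=A_0[\Z^m]=A_0[z_1^{\pm1},\dots,z_m^{\pm1}].
\]
Choose $s$ as in \ref{generic} for the set of all matrices over $A_0[z_1,\dots,z_m]$. Multiplying by monomials, we see that the conclusion of that lemma holds for all matrices over $R$. Since $Z\subset A$, evaluation at $s$ is a homomorphism $R\to A$. Write $A_s$ for the resulting $(A,R)$-bimodule.

\smallskip
\noindent\emph{The complex of jets.} Let $J=\cL[\varepsilon_1,\dots,\varepsilon_m]/(\varepsilon_1^2,\dots,\varepsilon_m^2)$. Make it an $(R,A)$-bimodule by letting $z_i$ act as $s_i+\varepsilon_i$. For $S\subset\{1,\dots,m\}$ put $V_S=J\prod_{i\notin S}\varepsilon_i$. The inclusions among the $V_S$ form a cube. Let $V$ be its total complex, with $V_S$ in degree $-|S|$. It projects onto $V_\emptyset\cong\cL$. We claim that
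\begin{equation}\label{pure}
\tp V^\sharp\le-m.
\end{equation}

For $i\notin S$ there is an exact sequence
\begin{equation}\label{jets}
0\to V_S\to V_{S\cup\{i\}}\overset{\varepsilon_i}{\longrightarrow}V_S\to0.
\end{equation}
Let $Y$ be presented by a matrix $f$. Substitute $z_k+\varepsilon_k$ for $z_k$ in $f$, for each $k\in S$. Written in the basis of monomials in these $\varepsilon_k$, the result is a block matrix $f_S$ over $R$. The group $\Hom_R(Y,V_S)$ consists of the columns $v$ over $\cL$ with $f_S(s)v=0$. To lift $v$ to $V_{S\cup\{i\}}$ is to solve $f_S(s)v'+\partial_if_S(s)v=0$. By the choice of $s$, the sequence \eqref{jets} therefore remains exact after applying $\Hom_R(Y,-)$.

These sequences are compatible with the inclusions in the other directions. So the total complex of the cube $\Hom_R(Y,V_S)$ is equivalent to that of the face $m\notin S$, shifted down by one. Repeating this $m$ times proves \eqref{pure}.

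\smallskip
\noindent\emph{Lifting the class.} Apply \ref{cube} with $G=\Z^m$ and $N=A_0$, so that $N_G=R\otimes_{A_0}R$. Define a map of $R$-bimodules $\cC(N_G)\to V\otimes_AA_s$ by sending the generator $1\otimes1$ of the summand $S$ to $\prod_{i\notin S}\varepsilon_i$. It is a chain map, because the left and right actions of $z_i$ on the target differ by $\varepsilon_i$. Let $y'$ be the image of $y_0$ in $\Phi_n(R;\cL\otimes_AA_s)$. By \ref{lift}, $y'$ lifts to $\Phi_n(R;V\otimes_AA_s)$.

Put $A_X=A_s\otimes_RX$. This is an $(A,\Lambda)$-bimodule containing $A_s$. By \eqref{pure} and \ref{wdim}, $\tp(V^\sharp\lot_AA_X)\le2-m$. So $\Phi_n(\Lambda;V^\sharp\lot_AA_X)=0$, by \ref{aus} and \ref{phi}(c). Hence $y'$ maps to zero in $\Phi_n(\Lambda;\cL^\sharp\lot_AA_X)$.

\smallskip
\noindent\emph{Returning to $A$.} Proposition \ref{trace} gives a commutative diagram
\[
\begin{CD}
\Phi_n(\Lambda;\cL^\sharp\lot_AA_X)@<<<\Phi_n(R;\cL\otimes_AA_s)@>>>\Phi_n(A;\cL)\\
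@V\cong VV @V\cong VV @V\cong VV\\
\Phi_n(A;A_X\lot_\Lambda\cL^\sharp)@<\alpha<<\Phi_n(A;A_s\lot_R\cL)@>\beta>>\Phi_n(A;\cL).
\end{CD}
\]
The evaluation map $A_X\lot_\Lambda\cL^\sharp\to A_s\otimes_R\cL\to\cL$ shows that $\beta$ factors through $\alpha$. Therefore $y'$ maps to zero in the upper right corner. Its image there is the image of $y$.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

\noindent{\sc Summary.} Theorems \ref{lp} and \ref{dies} together give $NK_*(A)=0$. We pass to several variables by a result of Davis, and then deduce Corollary \ref{seq}. \qed

\bigskip
The following consequence of Quinn's work on the Farrell--Jones conjecture for $\Z^r$ \cite{quinn} is \cite[Cor. 3]{davis}.

\begin{thm}[Davis]\label{davis}
Let $R$ be a unital ring and $n\in\Z$. If $NK_j(R)=0$ for $n-r+1\le j\le n$, then $K_n(R[t_1,\dots,t_r])=K_n(R)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{mt}]
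A von Neumann algebra is the product of a finite one and a properly infinite one. The latter is an infinite sum ring, and so are the polynomial rings over it. All their $K$-groups vanish \cite{wag}. We may thus assume that $A$ is as in \ref{setting}.

By \ref{lp} and \ref{phi}(a), the map $\Phi_*(A;A)\to\Phi_*(A;\cL)$ is an isomorphism. By \ref{dies} it is zero. So $\K^1(A[t])=\Phi(A;A)=0$, and $NK_*(A)=0$ by \ref{weights}(b). Now apply \ref{davis}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{seq}]
The ideal $J$ is the directed union of the ideals $fM$, where $f$ runs through the sequences of positive reals tending to zero. Each $fM$ is isomorphic to $M$ as a bimodule. By \ref{mt} and \ref{phi}, $\Phi(M;M)=\Phi(M;J)=0$, and so $\Phi(M;M/J)=0$.

As $J$ is flat and $J=J^2$, we have $M/J\lot_MM/J\simeq M/J$. Hence $\Phi(M/J;M/J)\simeq\Phi(M;M/J)=0$ by \ref{trace}. Then $M/J$ is $K$-regular by \ref{weights}(b) and \ref{davis}. Finally, $J$ and the polynomial rings over it are $H$-unital $\Q$-algebras, so they satisfy excision in $K$-theory \cite{sw}. The five lemma shows that $J$ is $K$-regular.
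\end{proof}

\begin{rem}\label{open}
The sequence $\omega$ in \ref{random} and the point $s$ in \ref{generic} depend on the trace. For a von Neumann algebra these choices can be glued over the center, and in case (b) one trace controls all ranks. We do not know how to make them simultaneously for all traces of a general $C^*$-algebra. In particular the argument does not reach simple algebras with infinitely many extremal traces.
\end{rem}

\appendix
\section{Operators of finite rank}

\noindent{\sc Summary.} We keep the notation of \ref{setting}, and prove that the bimodules $E/E_0$ of \eqref{EE} are induced from their corners (Proposition \ref{firm}). In case (a) this is immediate from spectral theory. In case (b) it needs the comparison hypothesis and a form of the noncommutative Lusin theorem. \qed

\bigskip
For algebras of finite radius of comparison, a statement close to the next one is proved in \cite{brttw}.

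\begin{lem}\label{dil}
In case (b), if $w\in\bar I=A\otimes\cK$ and $d_\tau(w^*w)<\infty$, then $w\in I$.
\end{lem}
\begin{proof}
We have $w=w'a$ with $w'\in\bar I$ and $a=|w|^{1/2}$, so it suffices to show that $a\in I$. By hypothesis $a\precsim1_r$ for some $r$.

Choose continuous functions $0\le f_k\le1$, each vanishing near zero, such that $f_k=1$ on $[1/k,\infty)$ and $f_{k+1}f_k=f_k$. Put $h_k=f_k(a)$. By \cite[Prop. 2.4]{ror1} and functional calculus, there are $x_k\in1_r\bar I$ with $x_k^*x_k=h_k^2$. The contraction $v_k=x_{k+1}x_k^*\in M_r(A)$ satisfies
\[
v_kx_kh_j=x_{k+1}h_j,\qquad v_k^*v_kx_kh_j=x_kh_j\qquad(j<k).
\]
Consider its unitary dilation, and the contractions $y_k\in1_{2r}\bar I$, given by
\[
U_k=\begin{pmatrix}v_k&-(1-v_kv_k^*)^{1/2}\\(1-v_k^*v_k)^{1/2}&v_k^*\end{pmatrix},\qquad y_k=U_1^*\cdots U_{k-1}^*\begin{pmatrix}x_k\\0\end{pmatrix}.
\]
Then $y_k^*y_k=h_k^2$, and $y_{k+1}h_j=y_kh_j$ for $j<k$. So $y_ka^{1/2}$ converges in norm to some $y\in1_{2r}\bar I$, and $a=y^*y\in I$.
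\end{proof}

\begin{lem}\label{lusin}
In case (b), let $0<p\le1$ or $p=2$.
\begin{itemize}
\item[(a)] An element $w\in L^p$ lies in $IL^p$ if and only if its left support is dominated by the support of some $a\in\bar I_+$ with $d_\tau(a)<\infty$.
\item[(b)] $L^p=IL^p+(L^p\cap\bar I)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) If $w=\sum x_iw_i$ is a finite sum with $x_i\in\cB e$, take $a=\sum x_ix_i^*$. Conversely, given $a$, we have $\chi_{(0,t]}(a)w\to0$ in $L^p$ as $t\to0$. Choose $t_j\downarrow0$ with $\|\chi_{(0,t_j]}(a)w\|_p\le4^{-j}$. Let $g$ be a continuous increasing function with $g(0)=0$ and $g(t_{j+1})=2^{-j}$. Summing over the intervals $(t_{j+1},t_j]$ shows that $w'=g(a)^{-1}w$ lies in $L^p$. Now $w=g(a)w'$, and $g(a)\in I$ by \ref{dil}.

(b) Finite matrices over $A$ are dense in $L^p$. So any $w\in L^p$ is a sum $\sum_{k\ge0}w_k$ of such matrices, with $\|w_k\|_p\le4^{-k}$ for $k\ge1$. Use the polar decomposition $w_k=v_k|w_k|$ to write
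\[
w_k=w_k'+w_k'',\qquad w_k'=v_k\min(|w_k|,2^{-k}),\qquad w_k''=v_k(|w_k|-2^{-k})_+.
\]
Both terms are matrices over $A$. Both series $\sum w_k'$ and $\sum w_k''$ converge in $L^p$, and the first also converges in norm. By Chebyshev's inequality, the support of $w_k''$ has trace at most $2^{-kp}$ for $k\ge1$. So $a=\sum c_kw_k''(w_k'')^*$, for small enough $c_k>0$, lies in $\bar I_+$ and has $d_\tau(a)<\infty$. By (a), $\sum w_k''\in IL^p$.
\end{proof}

\begin{prop}\label{firm}
Let $(E,E_0)$ be as in \eqref{EE}, and $P=E/E_0$. Then the multiplication map $\cB e\lot_AeP\to P$ is an equivalence.
\end{prop}
\begin{proof}
A row $x\in(\cB e)^r$ factors as $x=x'c$, where $x'\in(\cB e)^r$ and $c=(x^*x)^{1/4}\in M_r(A)$. If $w$ is a column over $A$ or over $eE$ with $xw=0$, then $cw=0$. It follows that $\cB e$ is a flat right $A$-module, that $\cB e\otimes_AeE\cong IE$, and that $\cB e\otimes_AeE_0\cong IE_0$. So it remains to prove
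\begin{equation}\label{last}
E=IE+E_0,\qquad IE\cap E_0=IE_0.
\end{equation}

In case (a), the comparison theorem shows that a projection $q\in\cN$ lies in $I$ if and only if $\tau(q)$ is bounded. Thus $\chi_{(t,\infty)}(|w^*|)\in I$ for $w\in E$ and $t>0$. In particular the bounded elements of $E$ lie in $\bar I$, and hence in $E_0$. Cutting $w$ at $t=1$ gives the first equality. If $w\in IE\cap E_0$, then its left support $q$ lies in $I$, and $w=qw\in IE_0$.

In case (b), the first equality follows from \ref{lusin}(b), since $L^p\cap\bar I\subset L^2$ for $p\le1$. If $w\in IL^2\cap\bar I$, then $w\in I=\cB e\cdot e\cB$ by \ref{dil}, and $e\cB\subset L^2\cap\bar I$. If $w\in IL^p\cap L^2$, then $w\in IL^2=\cB e\cdot eL^2$ by \ref{lusin}(a), and $eL^2\subset L^p\cap L^2$ by H\"older's inequality. This proves the second equality of \eqref{last}.
\end{proof}

\end{document}
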